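# Random Trees and Diamond Minors in Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many network problems are solved by replacing a graph metric with a random tree, at a cost equal to the expected stretch of the embedding. For planar graphs the worst case is Θ(log n), and better bounds are known under topological restrictions. The stretch is O(log γ) when the terminals lie on γ faces (Krauthgamer, Lee and Rika, 2019), and polynomial in j for j-outerplanar graphs (Chang, Conroy, Eliot, Le and Vinayak, 2026).

We determine the answer for every planar graph and every terminal set. Up to universal constants, the optimal stretch under worst-case edge lengths equals the order of the largest diamond graph that occurs as a minor rooted at the terminals. In particular, the stretch is O(j + log γ) when the terminals lie within j layers of γ faces, and both terms are necessary.

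We also prove that graphs of pathwidth p, planar or not, embed into random trees with stretch O(p). This is optimal, and improves the bound (4p)^(p³+1) of Lee and Sidiropoulos.

## 1 Introduction

We identify the topological obstruction to approximating a planar graph by random trees, and show that it gives the right bound for each individual graph. We begin with the terminology.

Graphs are finite, and connected unless stated otherwise. A *metric graph* G has positive edge lengths ℓ and shortest-path distance d_G. Fix a set T ⊆ V(G) of at least two *terminals*. A *stochastic terminal embedding* is a random map φ from V(G) into a random metric tree τ that never contracts a distance between terminals. Its *expected stretch* is the least K such that

$$\mathbb E\, d_\tau(\varphi(u),\varphi(v))\le K\,d_G(u,v)\qquad\text{for all }u,v\in V(G).$$

It suffices to check this on edges. Let str(G;T) be the supremum, over all edge lengths, of the best achievable expected stretch, and put str(G) = str(G;V(G)). For a finite metric space, str(X,d) is the best expected stretch of a non-contracting embedding into random trees.

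The *diamond* D₀ is a single edge, whose ends are its *poles*. To form D_{k+1}, replace each edge of a 4-cycle by a copy of D_k, and take two opposite vertices of the cycle as poles. The *diamond depth* dep(G;T) is the largest k such that G has a D_k minor with a terminal in every branch set.

Every n-vertex graph has str(G) = O(log n) [FRT04], and the diamonds show that this is tight for planar graphs [GNRS04]. Our main result says that they are the only obstruction in the plane.

**Theorem 1.1.** *There are constants c, C > 0 such that for every planar graph G and terminal set T,*

$$c\,(\mathrm{dep}(G;T)+1)\le \mathrm{str}(G;T)\le C\,(\mathrm{dep}(G;T)+1).$$

The lower bound follows directly from [GNRS04], so the content is the upper bound.

Random trees have long been a route to ℓ₁ embeddings and flow-cut gaps. A recent preprint [Ope26] proves that the planar flow-cut gap is bounded by a constant. We do not use that result. It does not settle the question for trees, where the stretch is unbounded.

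### 1.1 Face covers and outerplanarity

Say that T is *within j layers of γ faces* of a plane graph if each terminal can be reached from one of these faces by a curve that meets the drawing only in vertices, and in at most j of them.

For j = 1 this is a face cover, and Krauthgamer, Lee and Rika [KLR19] proved str(G;T) = O(log γ) for γ ≥ 2. For γ = 1 and T = V(G), it says that G is j-outerplanar. Here Chekuri, Gupta, Newman, Rabinovich and Sinclair [CGNRS06] obtained 2^{O(j)}, which was recently reduced to a polynomial in j [CCELV26].

**Corollary 1.2.** *If T is within j layers of γ faces of a plane graph G, then str(G;T) = O(j + log γ). In particular, j-outerplanar graphs have stretch O(j).*

Both terms are needed, since D_k is (k+1)-outerplanar and has at most 4^k faces.

### 1.2 Pathwidth

Lee and Sidiropoulos [LS13] proved that graphs of pathwidth p satisfy str(G) ≤ (4p)^(p³+1), and we know of no better published bound. For the weaker target ℓ₁, distortion O(√p) is known [AFGN18].

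**Theorem 1.3.** *Every graph G of pathwidth p ≥ 1 satisfies str(G) = O(p).*

This is optimal, because D_k has pathwidth O(k). We leave open whether Theorem 1.1 itself holds for all graphs.

## 2 Approximation by random trees

We first outline the proof of Theorem 1.1. A diamond is built by alternately joining two copies of a graph in series and in parallel. We show that undoing one such operation costs an *additive* constant in stretch.

The Peeling Lemma of [LS09] removes a set of vertices at a multiplicative cost. We instead recurse on clusters that are small compared with their distance from the removed set. Each edge then either enters the recursion or pays for one detour, whose length does not depend on the depth of the recursion. Partitions of this Whitney type go back to Lee and Naor [LN05].

There are two steps to undo. If the complicated parts of the graph never occur in parallel, their locations form a metric of constant stretch, and we peel it off. If they never occur in series, every cycle passes through few of them. We can then avoid cutting them until their own scale is reached.

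### 2.1 Random partitions, assemblies, and peeling

We use three known results. The diameter of a subgraph is measured in its own shortest-path metric. We write diam_H for diameter in the metric of H.

**Theorem 2.1** ([AGGNT19]). *For every planar metric graph and Δ > 0, there is a random partition of the vertices into clusters that induce connected subgraphs of diameter at most Δ, in which each edge e is cut with probability O(ℓ(e)/Δ).*

**Theorem 2.2** ([EGKRTT14]). *For every planar metric graph H and nonempty A ⊆ V(H), there is a random map f : V(H) → A that fixes A, has connected fibers, and satisfies 𝔼 d_H(f(u),f(v)) ≤ O(1)·d_H(u,v) for all u, v.*

Contracting the fibers gives a random minor M on A. Give each edge of M the d_H-distance between its ends as its length. Then d_M ≥ d_H on A, and 𝔼 d_M(f(u),f(v)) = O(d_H(u,v)).

**Theorem 2.3** ([GNRS04, CGNRS06]). *Every j-outerplanar graph has stretch 2^{O(j)}. With unit lengths, D_k requires expected stretch Ω(k).*

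**Lemma 2.4.** *Let H be a planar metric graph, let σ : V(H) → [0,∞) be 1-Lipschitz, and let 0 < ε ≤ 1. There is a random partition into connected clusters S of diameter at most ε·min_S σ, in which an edge xy is cut with probability O(ℓ(xy)/(ε·max{σ(x),σ(y)})).*

*Proof.* Vertices with σ = 0 are singletons. Choose θ ∈ [0,1] uniformly, and apply Theorem 2.1 to each layer {2^{i+θ} ≤ σ < 2^{i+1+θ}} with diameter bound ε2^{i+θ}.

The probability bound is trivial unless ℓ(xy) ≤ ½·max{σ(x),σ(y)}. In that case x and y lie in different layers with probability O(ℓ(xy)/σ(x)). Otherwise Theorem 2.1 gives the bound. ∎

#### 2.1.1 Gluing

A tree *dominates* a metric on a subset of its vertices if it contracts none of those distances. The induction needs trees of controlled diameter. Let κ(H) be the least K such that, for all edge lengths and all Δ > 0, there is a random tree τ ⊇ V(H) with these properties:

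- τ dominates min{d_H, Δ};
- τ has diameter at most 14Δ;
- 𝔼 d_τ(x,y) ≤ K·ℓ(xy) for every edge xy.

Clearly str(H) ≤ κ(H). Also κ does not increase on passing to a connected subgraph, since we may make the other edges longer than Δ.

An *assembly* of a metric graph H is a structure containing V(H), obtained by gluing objects of two kinds at single vertices of H in a tree-like pattern:

- *pieces*, which are connected subgraphs N of H, each with a *size* s(N) ≥ diam_H(N);
- *connectors*, which are metric trees, possibly with new vertices, that dominate d_H on the vertices of H they contain.

The *parts* of an assembly are its pieces and its connector edges. The size of a connector edge is its length. Two vertices are joined by a unique sequence of parts, and their *charge* is the sum of the sizes of these parts.

An edge of H is *cut* if it lies in no piece. A random assembly has *cost* at most c if 𝔼[charge(x,y)·1{xy is cut}] ≤ c·ℓ(xy) for every edge xy.

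**Lemma 2.5 (Gluing).** *Suppose that, for all edge lengths, a planar graph H has a random assembly of cost at most c whose pieces satisfy κ(N) ≤ K. Then κ(H) ≤ K + O(c+1).*

*Proof.* Fix Δ and an outcome of the assembly, and root it at a vertex o. Let y_N be the vertex through which the part N is entered from o. For x ∈ N put

$$\sigma_N(x)=\min\{d_N(y_N,x),\,s(N),\,\Delta\}.$$

We first build a tree τ_N for each part, with d_{τ_N}(y_N,x) ≤ 3σ_N(x). For a connector edge, just truncate its length at Δ.

For a piece, apply Lemma 2.4 with σ = σ_N and ε = 1/14. Embed each cluster S ∌ y_N according to the definition of κ, at scale min_S σ/14. Then join one vertex z ∈ S to y_N by an edge of length σ(z). The resulting tree satisfies the stated bound and dominates min{d_N, s(N), Δ}, which is at least min{d_H, Δ}. An edge cut by this partition has tree distance at most 6 times the larger σ-value of its ends. So each edge of N has expected stretch at most K + O(1).

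Glue these trees into a tree τ′. It dominates min{d_H, Δ}, and each pair has distance at most 6 times its charge. It remains to reduce the diameter.

Define g(o) = 0 and g(x) = g(y_N) + σ_N(x) for x ∈ N. Choose θ ∈ [0,Δ) uniformly, and give x the *level* ⌊(g(x)+θ)/Δ⌋. Follow the parts from x towards o, and let N(x) be the first one whose entry vertex has lower level than x. Group the vertices by level and by N(x). The vertices for which no such part exists form one group.

Each group lies within τ′-distance 6Δ of the entry vertex of N(x), or of o. For each group, take a fresh copy of the subtree spanning it and that vertex. Attach the copy at that vertex to a common hub, by an edge of length Δ. The resulting tree has diameter at most 14Δ and dominates min{d_H, Δ}.

Two vertices of one part that have the same level are in the same group. So an uncut edge xy is split between groups with probability at most ℓ(xy)/Δ, and a cut edge with probability at most charge(x,y)/Δ. This adds O(c+1) to the expected stretch. ∎

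#### 2.1.2 Peeling

**Lemma 2.6.** *Let H be a planar metric graph and let A ⊆ V(H) be nonempty. Then H has a random assembly of cost O(1 + str(A,d_H)) whose pieces N avoid A and satisfy diam_H(N) ≤ d_H(N,A)/5.*

*Proof.* Apply Lemma 2.4 with σ = d_H(·,A) and ε = 1/5. The clusters outside A are the pieces, with s(N) = d_H(N,A)/5. Independently, sample an optimal random tree for (A,d_H) and use it as a connector. Join each piece to a nearest point of A by a connector edge of length d_H(N,A).

Consider an edge xy and put s = max{σ(x),σ(y)}. It is cut with probability at most min{1, O(ℓ(xy)/s)}. Its ends are then at charge O(s) from two points of A, which are at distance O(s + ℓ(xy)) from each other. The bound follows by independence. ∎

### 2.2 Necklaces and thetas

Fix a planar graph G. A family 𝓕 of 2-connected subgraphs of G is *upward closed* if it contains every 2-connected subgraph that contains one of its *members*. A subgraph is *𝓕-free* if it contains no member, or equivalently if none of its blocks is a member. We consider two configurations.

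- A *necklace* consists of disjoint members B₁,…,B₆ and six disjoint paths. The i-th path joins B_i to B_{i+1} (indices mod 6) and otherwise avoids these members.
- A *theta* consists of disjoint connected sets X, Y, Z₁,…,Z₁₂, where each Z_i is adjacent to both X and Y and contains a member B_i.

Let X₀ be an edge. Obtain X_{j+1} from two copies of X_j, joined in series if j is even and in parallel if j is odd. Thus X_{2k} = D_k.

Let 𝓕_j consist of the 2-connected subgraphs B such that, for *all* distinct u, v ∈ B, there is an X_j minor in B with u and v in the branch sets of the two poles. By Menger's theorem, 𝓕_j is upward closed.

**Lemma 2.7.** *Let H be 2-connected. If j is even and H contains a necklace of 𝓕_j, or j is odd and H contains a theta of 𝓕_j, then H ∈ 𝓕_{j+1}.*

*Proof.* Fix distinct u, v ∈ H.

*Necklaces.* Join {u,v} to the necklace by two disjoint paths, ending at p and q. If p and q lie in one member, join them inside it by disjoint paths to its two attachment vertices, and go around the necklace. Otherwise one of the two arcs between p and q contains two members that avoid p and q.

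In both cases a u–v path passes through two disjoint members, entering and leaving each at distinct vertices. This gives two copies of X_j in series.

*Thetas.* Enlarge the sets of the theta so that they partition V(H). Call Z_i *good* if it contains two disjoint paths from B_i, one to a neighbor of X and one to a neighbor of Y. We first arrange that four of the sets are good.

Suppose Z_i is not good. By Menger's theorem, a single vertex of Z_i meets every path inside Z_i from B_i to a neighbor of X ∪ Y. All such vertices lie on one such path. Let z be the one nearest to B_i, and let W be the component of Z_i − z containing B_i − z. Every other such vertex also separates W from the neighbors of X ∪ Y.

Since H − z is connected, W has a neighbor in some Z_{π(i)} with π(i) ≠ i. Adding Z_{π(i)} to X therefore makes Z_i good. The graph with edges {i,π(i)} is 3-colorable, so there is a set I of four indices such that π(i) ∉ I whenever i ∈ I and π(i) is defined. Add all Z_m with m ∉ I to X.

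We now have four disjoint *lanes* from X to Y, each consisting of a path, a member, and a second path. Replace X and Y by minimal trees containing the ends of the lanes. Join {u,v} to this structure by two disjoint paths, ending at p and q. There are three cases.

- If p and q are interior to the same lane, join them within it to X and Y by disjoint paths. Three lanes remain.
- If both lie in X, delete an edge of X between them. Each resulting subtree contains the end of a lane, and one contains at least two such ends. Merge the other subtree with Y through one of its lanes. The case of Y is symmetric.
- Otherwise, merge the lanes whose interiors contain p or q into X and Y, so that p and q end up on opposite sides. At least two lanes remain.

In every case two lanes join disjoint connected sets containing u and v. This gives two copies of X_j in parallel. ∎

### 2.3 Graphs without necklaces

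**Proposition 2.8.** *Let 𝓕 be upward closed, and let H₀ be a 2-connected planar metric graph with no necklace. Then H₀ has a random assembly of cost O(1) whose pieces are 𝓕-free.*

Let H be a connected induced subgraph of H₀, and let Δ > 0. We use four definitions.

- An edge of H is *Δ-covered* if it lies in a member B ⊆ H of diameter at most Δ.
- H is *Δ-bounded* if any two of its vertices are joined by a path in H whose uncovered edges have total length at most Δ.
- A path Q in H is *taut* if its uncovered edges have total length at most 2Δ, and it is a shortest path in some subgraph of H that contains all covered edges.
- Vertices x, y ∈ H are *linked outside H* if x = y, or if H₀ has an x–y path with at least one internal vertex and no internal vertex in H.

If H is Δ-bounded, any two of its vertices are joined by a taut path. Every edge of a taut path has length at most 2Δ, and at most Δ if it is covered.

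**Lemma 2.9.** *Let Q be a taut path in H.*

1. *If the ends of Q are adjacent or linked outside H, then Q has length less than 50Δ.*
2. *Every path in H between the ends of Q has a vertex within distance Δ of each subpath of Q of length at least 50Δ.*

*Proof.* Let Q′ be a subpath of length at least 50Δ. Every interval of length 3Δ on Q meets a covered edge. So Q′ contains six covered edges that are more than 2Δ apart and more than Δ from its ends.

Take a member of diameter at most Δ through each of them. All edges of these members are covered. Since Q is taut, the members are disjoint and meet Q in disjoint stretches interior to Q′. Hence a path between the ends of Q that avoids these members and the interior of Q′ would close a necklace. This gives (2), and taking Q′ = Q gives (1). ∎

A Δ-bounded graph can have arbitrarily large diameter, as a long ladder shows. The next lemma says that it is nevertheless close to a tree. The construction is the standard one from layerings; see [CDNRV12].

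**Lemma 2.10.** *If H is Δ-bounded, there is a tree τ ⊇ V(H) with d_H ≤ d_τ ≤ d_H + C₁Δ on V(H), where C₁ is an absolute constant.*

*Proof.* Fix o ∈ H and put f = d_H(o,·). Let m(x,y) be the maximum, over x–y paths in H, of the minimum of f on the path. Since m(x,z) ≥ min{m(x,y), m(y,z)}, the function

$$t(x,y)=f(x)+f(y)-2m(x,y)$$

is a tree pseudometric. Checking edges shows that t ≤ d_H. It suffices to prove d_H ≤ t + O(Δ), since we can then hang each vertex from this tree by an edge of length O(Δ).

Take a taut x–y path. If it is shorter than 50Δ, we are done. Otherwise split it into consecutive windows of length between 50Δ and 102Δ. By Lemma 2.9(2), applied to a path attaining m(x,y), we have f ≥ m(x,y) − O(Δ) on every window.

Let P_x and P_y be shortest paths from o to x and to y. By the same lemma, each window is within Δ of P_x or of P_y. The first window meets P_x and the last meets P_y. So there are z ∈ P_x and z′ ∈ P_y near equal or consecutive windows. They satisfy d_H(z,z′) = O(Δ) and f(z), f(z′) ≥ m(x,y) − O(Δ). The walk from x through z and z′ to y has length at most t(x,y) + O(Δ). ∎

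**Lemma 2.11.** *If H is a Δ-bounded member, then every edge of H is 53Δ-covered.*

*Proof.* Some edge is Δ-covered, since otherwise H itself would be a member of diameter at most Δ. Contract the covered edges and take a shortest-path tree of the quotient. It has depth at most Δ. Let Γ consist of the edges of this tree and all covered edges. The uncovered edges of Γ are bridges of Γ, and they have total length at most 2Δ on any path of Γ.

For each edge g ∉ Γ, let Q_g be a shortest path in Γ between its ends. This path is taut, so it is shorter than 50Δ. The cycles Q_g + g, together with the cycles of covered edges, generate the cycle space of H.

Let e be an uncovered edge. Since H is 2-connected, its edges cannot be split into two nonempty classes with each generator inside one class. So there are generators Z₁,…,Z_n such that e ∈ Z₁, consecutive ones share an edge, and Z_n contains a covered edge. Take n minimal.

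Each Z_i then has the form Q_g + g. The paths Q_g belonging to Z₁,…,Z_{n−1} form a connected set of uncovered edges of Γ, which has diameter at most 2Δ. Let B be a member of diameter at most Δ that shares an edge with Z_n. Then Z₁ ∪ … ∪ Z_n ∪ B is 2-connected, hence a member. It contains e and has diameter at most 53Δ. ∎

*Proof of Proposition 2.8.* If H₀ is not a member, use it as the only piece. Otherwise put Λ = 2(50 + C₁), and let L ≥ 53 be a large constant. We recursively construct an assembly of each Δ-bounded member H that arises, maintaining the following property:

> (∗) Vertices linked outside H have charge at most ΛΔ.

We start with H₀ and Δ = diam(H₀).

*Partition.* Put u = Δ/L. Contract the u-covered edges of H, apply Theorem 2.1 with diameter bound u, and undo the contraction. Each cluster S is u-bounded, because a member of diameter at most u lies in a single cluster.

*Inside a cluster.* A block of S that is a member is again u-bounded, and we recurse on it with parameter u. The other blocks contain no u-covered edge. Each component of their union is therefore 𝓕-free and has diameter at most u. We make it a piece of size u. Gluing at the cut vertices gives an assembly of S.

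Let x and y be linked outside S. The chain of blocks from x to y contains at most ten members. Otherwise the first, third, …, eleventh of them would form a necklace with the outside path. For each of these member blocks, the vertices where the chain enters and leaves are linked outside that block. By (∗) for the blocks,

$$\mathrm{charge}(x,y)\le(10\Lambda+11)\,u. \tag{1}$$

*Between clusters.* In the whole graph H₀, contract each cluster to a vertex, keeping parallel edges. Take the blocks of the resulting graph, and repeatedly merge blocks that share a vertex outside H. Call the resulting sets of edges *zones*.

The incidence graph of zones and clusters is a tree, and each cluster lies in at most one block of each zone. Consequently, if two edges of one zone leave a cluster S, their ends in S are linked outside S. For each incident cluster and zone, choose one such end as a *port*. Connect the ports of each zone by a separate copy of the tree from Lemma 2.10. This gives an assembly of H.

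Now let x, y ∈ H be linked outside H, or let xy be an edge between two clusters. Then d_H(x,y) < 50Δ by Lemma 2.9(1). If x ≠ y, they are ends of edges of one zone. Each is linked outside its cluster to the corresponding port, so it is within distance 50u of that port. Using (1),

$$\mathrm{charge}(x,y)\le 2(10\Lambda+11)u+100u+(50+C_1)\Delta\le\Lambda\Delta$$

for large L. This proves (∗), and it also bounds the charge of every edge cut at this step.

*Cost.* At a step (H,Δ), an edge e can be cut only if it is not (Δ/L)-covered in H. It is then cut with probability O(L·ℓ(e)/Δ), so the step contributes O(ℓ(e)) in expectation.

Such an edge cannot belong to a member on which we recurse two steps later. Indeed, Lemma 2.11 would place it in a member inside H of diameter at most 53Δ/L² ≤ Δ/L. So at most two steps contribute for each edge. The same lemma shows that the recursion terminates. ∎

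### 2.4 Graphs without thetas

#### 2.4.1 Excluding K₂,₁₂

We first treat the metrics that will be peeled off. The structure found below is close to Ding's description of graphs without a large K_{2,t} minor [Din17]. We give a direct argument.

A *network* is a multigraph N with poles u, v such that adding a new edge uv makes it 2-connected; we count a pair of parallel edges as 2-connected. Given disjoint connected sets U ∋ u and V ∋ v, a *rung* is a connected set outside U ∪ V that is adjacent to both. Let rg(N) be the largest number of disjoint rungs, over all choices of U and V.

By Tutte's decomposition [Tut66], a network other than a single edge arises from a *skeleton* by replacing its edges with smaller networks, its *children*. The skeleton is a path of two edges, a pair of parallel edges, or R − uv for a simple 3-connected graph R. The value of rg for a child is at most its value for the parent.

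**Lemma 2.12.** *Let e and f be distinct edges of a 3-connected graph R, and suppose some vertex w lies on neither. Then there are two disjoint paths joining the ends of e to the ends of f, and a connected set outside these paths that is adjacent to both.*

*Proof.* Since R − w is 2-connected, there are such paths P₁, P₂ avoiding w; one of them may be a single vertex. Choose them so that the component W of R − P₁ − P₂ containing w is as large as possible. We are done unless all neighbors of W lie on one path, say P₁.

There are at least three such neighbors. Let x and y be the extreme ones. Since R − {x,y} is connected, some path leads from a vertex z of P₁ strictly between x and y to a vertex z′ of P₁ ∪ P₂ outside P₁[x,y], with its interior avoiding W ∪ P₁ ∪ P₂.

If z′ ∈ P₁, rerouting P₁ along this path frees x or y and enlarges W, a contradiction. So z′ ∈ P₂. Reroute P₁ through W from x to y. The old interior of P₁[x,y], together with the interior of the z–z′ path, is the required set. ∎

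**Lemma 2.13.** *Every planar graph M with no K₂,₁₂ minor has str(M) = O(1).*

*Proof.* Trees for the blocks can be glued at cut vertices, so assume that M is 2-connected. View it as a network whose poles are the ends of an edge. Then rg(M) ≤ 11, and every 3-connected graph R in its decomposition is a minor of M.

*Skeletons have bounded stretch.* Suppose such an R is not 15-outerplanar. Then it has 14 disjoint nested cycles. Take three disjoint paths across the annulus between the innermost and outermost cycles. Two of the paths bound a disc containing the third. Each of the twelve other cycles has a subpath crossing this disc, and that subpath meets the third path. The interiors of these subpaths give a K₂,₁₂ minor, a contradiction. So every skeleton has stretch O(1) by Theorem 2.3.

*Substitution.* Suppose a planar graph N arises from a graph Σ by replacing edges with networks that satisfy κ ≤ K. The metric on V(Σ) is a shortest-path metric of Σ. Lemmas 2.6 and 2.5, with A = V(Σ), give

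$$\kappa(N)\le K+O(\mathrm{str}(\Sigma)). \tag{2}$$

In particular, skeletons satisfy κ = O(1).

*Induction.* We show that each network N in the decomposition has κ(N) = O(q+1), where q = rg(N). If q = 0, then N consists of parallel edges. Let q ≥ 1, and call a descendant of N *heavy* if it has q rungs and *light* otherwise.

Start with a single edge representing N. Whenever an edge represents a network with a heavy child, replace it by the skeleton of that network. Call the final graph Σ₀.

The replacements are severely restricted, since no network here has q+1 rungs. In a parallel replacement, only one child is heavy. In a 3-connected replacement, Lemma 2.12 supplies an extra rung beside the heavy child, unless R = K₄ and that child sits on the edge xy disjoint from uv. In this last case the four children on the cycle u, x, v, y are light, since otherwise one of them supplies an extra rung.

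Give Σ₀ arbitrary lengths, and delete a longest edge from each of these 4-cycles. The cycles are edge-disjoint, so distances grow by a factor of at most 3.

The remaining graph is outerplanar. To see this, maintain a Hamiltonian path between the poles that contains all edges still to be replaced, with all other edges forming noncrossing chords. A series replacement subdivides an edge of the path, and a parallel replacement adds a chord. A K₄ replacement, after the deletion, substitutes a three-edge path with middle edge xy and adds one chord. Hence str(Σ₀) = O(1).

Each heavy network still represented by an edge of Σ₀ has only light children. Replace these edges by their skeletons, obtaining Σ₁. By (2), str(Σ₁) = O(1). Finally, N arises from Σ₁ by substituting light networks, and a second application of (2) completes the induction. ∎

#### 2.4.2 Peeling off the members

**Proposition 2.14.** *Let 𝓕 be upward closed, and let H be a planar metric graph with no theta. Then H has a random assembly of cost O(1) whose pieces are 𝓕-free.*

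*Proof.* Assume that H contains a member. Examine its members in increasing order of ρ(B) = diam_H(B). Select B if its distance from every previously chosen center exceeds 4ρ(B), and in that case choose any vertex of B as its center.

Write B_i, a_i, ρ_i for the selected members, their centers and their diameters, and let A be the set of centers. Then d_H(a_i,a_m) > 4·max{ρ_i,ρ_m} for i ≠ m. Moreover, every member B satisfies d_H(B,A) ≤ 4ρ(B).

The pieces given by Lemma 2.6 are 𝓕-free. Indeed, a member B inside one of them would satisfy ρ(B) ≤ d_H(B,A)/5 ≤ 4ρ(B)/5. It remains to show that str(A,d_H) = O(1).

The B_i are disjoint. Form Ĥ by contracting each B_i to a_i and adding ρ_i to the length of every edge leaving B_i. Distances between centers do not decrease.

They also grow by a factor of at most 3. A shortest path between two centers that meets B_i has length at least ρ_i inside the ball of radius 2ρ_i around a_i. These balls are disjoint, and the modification adds at most 2ρ_i for each such i.

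Apply Theorem 2.2 to Ĥ and A. Every branch set of the resulting minor M contains a member. So a K₂,₁₂ minor in M would give a theta in H. Lemma 2.13 therefore applies to M, and composing the two embeddings gives str(A,d_H) = O(1). ∎

### 2.5 From ranks to random trees

*Proof of Theorem 1.1.* Let K_j be the maximum of κ over the connected 𝓕_j-free subgraphs of G. An 𝓕₀-free connected graph is a tree. Using it as its own connector in Lemma 2.5 gives K₀ = O(1).

Let H be connected and 𝓕_{j+1}-free. By Lemma 2.7, its 2-connected blocks contain no necklace of 𝓕_j if j is even, and no theta of 𝓕_j if j is odd. Apply Proposition 2.8 or 2.14 to each such block, and make each bridge a piece. Gluing at the cut vertices gives a random assembly of H of cost O(1) with 𝓕_j-free pieces. By Lemma 2.5,

$$K_{j+1}\le K_j+O(1).$$

If G has no D_{k+1} minor, it is 𝓕_{2k+2}-free, so str(G) = O(k+1).

For a general terminal set, apply Theorem 2.2 with A = T. The resulting minor M is planar, and a D_k minor of M is a minor of G with a terminal in every branch set. Embedding M as above proves the upper bound.

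For the lower bound, take a D_k minor of G with a terminal in every branch set. Give length 1 to the edges representing edges of D_k. Give negligible length to the edges inside branch sets, and very large length to all others. One terminal from each branch set then reproduces the metric of D_k arbitrarily well, and Theorem 2.3 applies. ∎

*Proof of Corollary 1.2.* Consider a D_k minor with a terminal in every branch set, drawn as inherited from G. Mark a point in each of the γ faces. Every vertex of D_k can be reached from a marked point by a curve that meets the drawing in at most j vertices and nowhere else.

A copy of D_i with i ≥ 4 contains three internally disjoint paths from a pole to a neighboring vertex of its top-level 4-cycle. Two run through the halves of the copy of D_{i−1} between these vertices, and the third runs around the 4-cycle. We can choose each path to pass through a copy of D_{i−4} that is disjoint from the other two paths.

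The three paths divide the sphere into three regions. The boundary cycle of each region separates that region from the copy on the remaining path.

Give every marked point weight 1. Choose a region containing at least a third of the total weight, halve the weights in it, and continue inside the copy that it is separated from. After n = ⌊k/4⌋ steps, the total weight is at most γ(5/6)ⁿ.

The cycles chosen are disjoint from one another and from the final copy. Take a vertex of that copy. The curve reaching it from a marked point crosses fewer than j of these cycles, so that point has weight at least 2^{−j}. Thus 2^{−j} ≤ γ(5/6)ⁿ, and k = O(j + log γ). Now apply Theorem 1.1. ∎

## 3 Graphs of bounded pathwidth

We now prove Theorem 1.3. As in [AFGN18], we lower the pathwidth by deleting a shortest path. Near that path, two distance functions suffice to form small clusters, so planarity is not needed. Here graphs may be disconnected.

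**Lemma 3.1.** *There is a constant C with the following property. For every metric graph H of pathwidth at most p and every Δ > 0, there is a random tree τ ⊇ V(H) with a hub o such that:*

- *τ dominates min{d_H, Δ};*
- *Δ/2 ≤ d_τ(o,x) ≤ 3Δ for every x ∈ V(H);*
- *𝔼 d_τ(x,y) ≤ C(p+1)·ℓ(xy) for every edge xy.*

*Proof.* We use induction on p, starting from the empty graph at p = −1. Trees for different components can be joined at their hubs, so assume that H is connected.

Take a path decomposition with nonempty bags. Let P be a shortest path from a vertex a of the first bag to a vertex of the last. It meets every bag, so H − P has pathwidth at most p − 1. Put

$$\sigma=d_H(\cdot,P),\qquad g=d_H(a,\cdot),\qquad \rho_i=2^{-i-\theta}\Delta/21\quad(i\ge0),$$

where θ ∈ [0,1] is uniform. We build τ in three steps, using independent random offsets.

1. Cut P according to intervals of g of length Δ, with a random offset. Attach each segment to o by an edge of length Δ.

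2. Call x *far* if σ(x) > ρ₀. Embed the subgraph induced by the far vertices inductively at scale Δ, and identify its hub with o.

3. Divide each layer {ρ_{i+1} < σ ≤ ρ_i} into *cells* according to intervals of g of length ρ_i, with a random offset. Embed each cell inductively at scale 5ρ_i. Choose as its *anchor* a point of P nearest to one of its vertices, and join the hub of the cell to the anchor by an edge of length 6ρ_i.

Two vertices of a cell have nearest points on P whose g-values differ by at most 3ρ_i. Since P is a shortest path from a, the cell satisfies diam_H ≤ 5ρ_i. All its vertices are thus within distance 6ρ_i of the anchor.

Domination follows, since every path between vertices of H through o has length at least Δ. A vertex that is not far has depth between Δ and 2Δ + 6ρ₀ + 15ρ₀ ≤ 3Δ.

Consider an edge xy. If both ends are far or both lie in one cell, its expected stretch is at most Cp by induction. Call it *separated* otherwise, and put s = min{max{σ(x),σ(y)}, Δ}. As in Lemma 2.4, it is separated with probability at most min{1, O(ℓ(xy)/s)}.

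Suppose it is separated. If one end is far, then s ≥ Δ/42, and d_τ(x,y) ≤ 6Δ = O(s). Otherwise each end is within tree distance O(s) of its anchor, where a vertex of P is its own anchor. The two anchors are at distance O(s + ℓ(xy)) along P. They fall in different segments with probability O((s + ℓ(xy))/Δ), so their expected tree distance is O(s + ℓ(xy)).

Separation therefore contributes O(ℓ(xy)) in expectation, with an absolute constant. Choosing C at least this constant completes the induction. ∎

Taking Δ = diam(G) proves Theorem 1.3.
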